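# A linear bound on the number of ends of an embedded minimal surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M\subset\mathbb R^3$ be a complete, connected, embedded minimal surface of finite genus $g$ with a finite number $r$ of ends. We prove that $r\le C(g+1)$ for a universal constant $C$. Up to this constant, it is the inequality conjectured by Hoffman and Meeks. It follows that the Morse index of a non-flat embedded minimal surface of finite total curvature is comparable to $g+1$.

## 1. Introduction

Let $M\subset\mathbb R^3$ be a complete, connected, embedded minimal surface of finite genus $g$ with $r<\infty$ ends. Such a surface is proper [6], and if $r\ge2$ it has finite total curvature [8]. In that case $M$ is conformally a closed surface $\overline M$ with $r$ punctures. After a rotation, its ends are graphs of functions $a\log|x|+b+O(|x|^{-1})$ over the horizontal plane, ordered by height. We denote by $\nu$ the unit normal, by $\pm\kappa$ ($\kappa\geq 0$) the principal curvatures, and by $\mu=\kappa^2dA$ the curvature measure. The Jorge–Meeks formula [11] reads

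$$\mu(M)=4\pi(g+r-1).\tag{1.1}$$

The goal of this paper is to bound $r$ in terms of $g$. Hoffman and Meeks conjectured that $r\le g+2$, see [10]. López and Ros [12] proved this for $g=0$. For arbitrary genus, the best result we know of is due to Meeks, Pérez and Ros [14], who showed that $r$ is bounded by some function of $g$; see also the survey [19]. Their proof simplifies the topology one scale at a time. It needs the genus to be fixed, and it gives no growth rate for the bound.

In what follows, $B(x,s)$ is a Euclidean ball and $B_M(x,s)$ an intrinsic one. The *flux* of a 1-chain $\gamma$ in $M$ is $\int_\gamma\nu\times\gamma'\,ds$. It is a homology invariant of cycles, and it is vertical for a loop around an end.

**Theorem 1.1 (Linear bound on the number of ends).** *There is a constant $C$ such that every complete, connected, embedded minimal surface in $\mathbb R^3$ of finite topology, with genus $g$ and $r$ ends, satisfies*
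$$r\le C(g+1).$$

The proof is by contradiction. It does not compute $C$, and the sharp inequality $r\le g+2$ is not obtained.

One step of the proof resembles the idea behind the Structure Theorem of Meeks and Pérez [13]. The local pictures of a surface on its different scales form a tree, or *hierarchy*, whose size is controlled linearly by a quantity that adds over disjoint pieces. In [13] this quantity is the index, which stays bounded. Here it is the total curvature, which diverges, and we use the linear count to describe the local picture at most points rather than at all of them.

The counting statement, in Section 3, is a version for measures of a lemma of Benjamini and Schramm [2]. Related arguments appear in Song [21] and, for surfaces of sublinear genus, in Namazi, Pankka and Souto [18].

To apply the count, we must know that little curvature lies in stacks of nearly parallel sheets. This is shown in Section 2 with a two-point function in the style of Andrews [1] and Brendle [3], with ellipsoids in place of balls. Section 4 gives a direct proof of a special case of the vertical flux obstruction of López–Ros [12] and Pérez–Ros [20].

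Theorem 1.1 is proved in Section 5. As in [14], we find separating curves, whose flux must be vertical, and contradict this. The two-column configuration in the last step is modelled on the parking garage structures of [7, 16]. Section 6 contains the application to the index. The main results we quote are stated in the Appendix as (R1)–(R4).

## 2. The clearance of an embedded minimal surface

In this section $M$ is as above, with $r\ge2$.

**Definition 2.1.** For $x,y\in M$, put $v=y-x$ and $z=\langle v,\nu(x)\rangle$. The *clearance* of $M$ at $x$ is
$$h(x)=\inf\Big\{\frac{|v|^2+3z^2}{|z|}\ :\ y\in M,\ z\ne0\Big\}.$$

Thus the two open ellipsoids $\{|v|^2+3z^2<h(x)|z|\}$, tangent to $M$ at $x$, are disjoint from $M$. The function $h$ is positive and continuous, and it scales like a length. Letting $y\to x$ gives $\kappa h\le2$, and the infimum is attained when $\kappa h<2$. On the ends, $\kappa=O(|x|^{-2})$ and $h=O(\log|x|)$, so $\kappa h\to0$ at infinity.

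**Lemma 2.2.** *There is a universal $c_0>0$ such that $M\cap B(x,c_0h(x))$ is a single graph over a domain of $T_xM$, with gradient at most $1$ and with $\kappa\le 1/(c_0h(x))$.*

*Proof.* Let $R(x)$ be the supremum of the radii $R$ for which $M\cap B(x,R)$ is connected and satisfies $\kappa\le1/(10R)$. It suffices to bound $h/R$.

Suppose that $R(x_n)=1$ and $h(x_n)\to\infty$ on a sequence of surfaces, with $x_n=0$ and a fixed tangent plane there. The ellipsoids exhaust the two open half-spaces, so the surfaces converge as sets to a subset of that plane. The convergence has multiplicity one near $0$. By (R1) it is smooth with multiplicity one everywhere. Hence $R(x_n)\ge2$ for large $n$, a contradiction. ∎

**Lemma 2.3.** *There is a universal $\delta_0\in(0,1)$ such that $h$ is locally semiconcave on $\{\kappa h<\delta_0\}$, and there, in the sense of distributions,*
$$\Delta\log h\le-\kappa^2-\tfrac18|\nabla\log h|^2.\tag{2.1}$$

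*Proof.* Scale so that $h(x)=1$. Let $y$ attain the infimum, and orient $M$ so that $z>0$. Lemma 2.2 bounds the third derivatives of the graph near $x$. So if $\delta_0$ is small, $|v|$ has a universal positive lower bound, and so does $z=|v|^2+3z^2$.

For a suitable orthonormal basis $e_1,e_2$ of $T_xM$ and some $t\in[0,\pi)$ bounded away from $\pi$,
$$v=\tfrac14\sin t\,e_1+z\nu,\qquad z=\tfrac18(1+\cos t).$$
The plane $T_yM$ is tangent to the ellipsoid. Define a conformal linear map $P\colon T_xM\to T_yM$ by
$$Pe_1=\cos t\,e_1-\tfrac12\sin t\,\nu,\qquad Pe_2=ae_2,\qquad a=\big(1-\tfrac34\sin^2t\big)^{1/2}.$$

Regard $v$, $z$ and $\varphi=(|v|^2+3z^2)/z$ as functions of $\xi\in T_xM$, by evaluating them on the pair $(\exp_x\xi,\exp_yP\xi)$. Then $\varphi\ge h\circ\exp_x$, with equality at $0$.

At $\xi=0$ we have $v_i=Pe_i-e_i$. Also $\Delta v=0$, because $M$ is minimal and $P$ is conformal. Let $A$ be the shape operator at $x$. Using $\Delta\nu=-2\kappa^2\nu$ and differentiating $\varphi z=|v|^2+3z^2$, we get
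$$z_i=\langle v_i,\nu\rangle-\langle v,Ae_i\rangle,\qquad \Delta z=-2\sum_i\langle v_i,Ae_i\rangle-2\kappa^2z,$$
$$z\varphi_i=2\langle v,v_i\rangle+(6z-1)z_i,$$
$$z\Delta\varphi=2\sum_i|v_i|^2+6|\nabla z|^2-2\langle\nabla\varphi,\nabla z\rangle+(6z-1)\Delta z.$$

Put $\tau=4\tan(t/2)$. If $A=0$, substitution gives $\nabla\varphi=-\tau e_1$ and $z\Delta\varphi=2(1-a)^2$. Since $1-a\le\min\{\frac12,\frac34\sin^2t\}$, in this case
$$\Delta\varphi=\frac{(1-a)^2}{1-\cos t}\,\tau^2\le\tfrac34\tau^2.$$

For general $A$, the vectors $\nabla z$ and $\nabla\varphi$ change by $O(\kappa t)$. Moreover $\sum_i\langle v_i,Ae_i\rangle=O(\kappa t^2)$ and $6z-1=\frac12+O(t^2)$. Therefore
$$|\nabla\varphi|^2=(1+O(\kappa))\tau^2,\qquad\Delta\varphi\le\big(\tfrac34+O(\kappa)\big)\tau^2-\kappa^2.$$
For small $\delta_0$, $\varphi$ thus satisfies (2.1) at $0$. These upper barriers have locally bounded Hessians, so $h$ is locally semiconcave and (2.1) holds in distributions. ∎

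**Proposition 2.4.** *For $0<\delta<\delta_0/2$,*
$$\mu(\{\kappa h\le\delta\})\le\frac{16\,\mu(M)}{\log(\delta_0/2\delta)}.$$

*Proof.* Put $\ell=\log(\delta_0/2\delta)$. Let $\eta$ equal $1$ on $\{\kappa h\le\delta\}$, equal $0$ on $\{\kappa h\ge\delta_0/2\}$, and be affine in $\log(\kappa h)$ in between. Then $1-\eta$ has compact support, disjoint from the zeros of $\kappa$.

Since $M$ is parabolic, there are cutoff functions $\zeta\uparrow1$ with $\int|\nabla\zeta|^2\to0$. Test (2.1) with $\eta\zeta^2$ and with $\eta^2\zeta^2$, and absorb the cross terms in the gradient term. In the limit,
$$\int\langle\nabla\eta,\nabla\log h\rangle\ge0,\qquad\int\eta^2\kappa^2\le8\int|\nabla\eta|^2.$$
The identity $\Delta\log\kappa=-2\kappa^2$, valid where $\kappa>0$, gives
$$\int\langle\nabla\eta,\nabla\log\kappa\rangle=-2\int(1-\eta)\kappa^2\ge-2\mu(M).$$
Hence $\ell\int|\nabla\eta|^2=-\int\langle\nabla\eta,\nabla\log(\kappa h)\rangle\le2\mu(M)$, and the estimate follows. ∎

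## 3. Counting the branchings of a hierarchy

Let $\mu$ be a finite measure on $\mathbb R^3$ without atoms, and let $\lambda>1$, $m>0$. We say that $B(x,s)$ is *$(\lambda,m)$-branching* if
$$\mu\big(B(x,\lambda s)\setminus B(p,s/\lambda)\big)\ge m\quad\text{for every }p\in\mathbb R^3.$$

**Lemma 3.1.** *A pairwise disjoint family of $(\lambda,m)$-branching balls has at most $C(\lambda)\mu(\mathbb R^3)/m$ members.*

*Proof.* By the usual one-third shift, there are eight dyadic grids such that every ball $B(x,\lambda s)$ lies in a cube $Q$ of one of them, of side at most $12\lambda s$. After $k=k(\lambda)$ subdivisions, $Q$ splits into $D=8^k$ cubes of diameter less than $s/\lambda$.

Call a cube *heavy* if its measure is at least $m/D$. The heavy cubes of a grid form a forest under inclusion. Its minimal elements are disjoint, so there are at most $D\mu(\mathbb R^3)/m$ of them. The same bound then holds for the number of cubes with two or more heavy children.

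If $B(x,s)$ is branching, at least two of the $D$ subcubes of $Q$ are heavy; otherwise we could take $p$ in the only heavy one, or anywhere if there is none. So some cube at most $k$ generations below $Q$ has two heavy children. Such a cube arises from at most $C(\lambda)$ disjoint balls. ∎

## 4. Minimal planar domains with one end

**Lemma 4.1.** *Let $P$ be a complete minimal surface of genus zero with two boundary curves and one end, which is horizontal and of planar or catenoidal type. Suppose that each boundary curve is a strictly convex curve in a horizontal plane transverse to $P$. Then these curves cannot both have vertical flux.*

*Proof.* Let $\overline P$ be the compact annulus obtained by adding the end. Let $G$ be the stereographic Gauss map, with $G=0$ at the end, and let $\phi$ be the height differential.

If both fluxes are vertical, then $G\phi=dF_1$ and $\phi/G=dF_2$ are exact. The function $F_1$ is holomorphic on $\overline P$, and $F_2$ has exactly one pole, which is simple. All zeros of $dF_1$ and $dF_2$ have even order. Indeed, at a vertical point of $P$, $\phi$ vanishes to the order of the zero or pole of $G$. If $G$ has order $k$ at the end, then $G\phi$ has order $2k-2$ there.

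Along $\partial P$, $\phi$ is imaginary and nonzero, and $\arg G$ turns monotonically by $\pm2\pi$ on each curve. So $F_1$ and $F_2$ map each boundary curve to a simple convex curve, with opposite rotation indices.

Let $s\in\{-2,0,2\}$ be the sum of the two indices for $F_1$. By the argument principle, $dF_1$ has $s$ zeros and $dF_2$ has $2-s$ zeros. There are two possibilities.

- If $s=2$, then $F_1$ has a point of local degree three. But the winding numbers of the boundary show that it takes a generic value at most twice.
- If $s=0$, then $F_2$ has a point of local degree three. But it has one pole and boundary indices $+1,-1$, so it also takes a generic value at most twice.

Both are impossible. ∎

**Remark 4.2.** Suppose that an annular end has curvature less than $2\pi$, and that $\nu$ maps its boundary into a small spherical cap. Then the cap contains a vertical vector. Otherwise the extended Gauss map, being open, would cover the complement of the cap.

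## 5. The proof of Theorem 1.1

### 5.1 Strategy of the proof

Suppose that the theorem fails. Then there are surfaces $M_n$ of finite total curvature, with horizontal ends, such that $r_n/(g_n+1)\to\infty$. By (1.1), $\mu(M_n)=(4\pi+o(1))r_n$. We pass to subsequences without further mention.

**Step 1.** At most points, in the sense of $\mu$, the local picture of $M_n$ is a catenoid, a helicoid or a Riemann minimal example (Section 5.2).

**Step 2.** Catenoids and Riemann examples carry a negligible part of the curvature (Section 5.3).

**Step 3.** Some end is stretched between two helicoids, and this produces a null-homologous cycle in $\overline M_n$ with non-vertical flux (Sections 5.4 and 5.5).

### 5.2 Local pictures around most points

**Proposition 5.1.** *For each $\varepsilon>0$ there are sets $T_n\subset M_n$ with the following properties.*

*(A1) $\mu(M_n\setminus T_n)\le\varepsilon r_n$ for large $n$.*

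*(A2) Whenever $x_n\in T_n$, a subsequence of $(M_n-x_n)/h(x_n)$ converges smoothly on compact sets, with multiplicity one, to a catenoid, a helicoid or a Riemann example.*

*Proof.* By Proposition 2.4, choose $\delta$ so that $X_0=\{\kappa h<\delta\}$ has measure at most $\varepsilon r_n/4$. Its complement is compact. Put $s_x=c_0h(x)/5$. By Lemma 2.2 and Vitali's covering lemma, any $X\subset M_n\setminus X_0$ contains at least $c\mu(X)$ points $x$ whose balls $B(x,s_x)$ are disjoint, with $c>0$ universal.

For $k\ge2$, let $X_k$ be the set of $x\notin X_0$ for which $B(x,s_x)$ is $(k,m_k)$-branching. By Lemma 3.1, we can fix $m_k$ independently of $n$ so that $\mu(X_k)\le2^{-k}\varepsilon r_n$.

Let $X_k'$ be the set of $x\notin X_0$ for which $M_n\cap B(x,kh(x))$ contains two loops with nonzero intersection number, along which $h(x)/k\le h\le kh(x)$. Choose points of $X_k'$ with disjoint balls as above. If the loops of two such points meet, the points have comparable clearances and lie at comparable distance. So each pair of loops meets at most $C(k)$ other pairs. There are at most $g_n$ mutually disjoint pairs, and hence $\mu(X_k')\le C'(k)g_n$.

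Let $T_n$ be the complement of $X_0$, of all the $X_k$, and of the $X_k'$ with $k\le k_n$. If $k_n\to\infty$ slowly enough, (A1) holds.

To prove (A2), translate and rescale so that $x_n=0$ and $h(x_n)=1$, and put $s=c_0/5$. For each $k$ there is a point $p_{n,k}$ such that
$$\mu\big(B(0,ks)\setminus B(p_{n,k},s/k)\big)<m_k.$$
We may assume that $p_{n,k}$ converges in $\mathbb R^3\cup\{\infty\}$ for each $k$. Then the curvature measures are locally bounded away from at most one point $q$.

By (R2), $\kappa$ is locally bounded outside a closed countable set $W$, consisting of $q$ and the large atoms of the limit measure. So $M_n$ converges in $\mathbb R^3\setminus W$ to a minimal lamination. By Lemma 2.2, $M_n$ has a single sheet near $0$, and it converges to part of a leaf $L$. This leaf is not flat, since $\kappa(x_n)\ge\delta$.

If a second sheet of $M_n$ approached $L$ somewhere, Harnack's inequality along a path in $L$ would bring it close to $0$. Hence each compact domain of $L$ has a neighborhood that $M_n$ meets in exactly one graph. On this graph $h$ is bounded above and away from zero. Since $x_n\notin X_k'$ for each fixed $k$ and large $n$, $L$ has genus zero.

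By (R3), $L$ is the only leaf, and $\overline L$ is smooth and properly embedded. A point of $W\setminus\overline L$ is the center of a small sphere missing $\overline L\cup W$. For large $n$, $M_n$ misses this sphere, and so it misses the enclosed ball. Thus $M_n\to\overline L$ as sets. By (R1) the convergence is smooth everywhere, and (R4) identifies $\overline L$. ∎

We call the limit in (A2) the *local picture* at $x_n$. For fixed $\varepsilon$, these pointed limits form a compact family.

**Remark 5.2.** Let $x_n$ and $y_n$ be two sequences as in (A2), possibly for different values of $\varepsilon$. Suppose that $B(x_n,Ch(x_n))$ meets $B(y_n,Ch(y_n))$ for a fixed $C$. Then the point with the smaller clearance lies in a bounded part of the picture of the other. So the clearances are comparable and the two pictures agree up to a similarity. We identify them in this case.

### 5.3 Excluding catenoids and Riemann examples

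**Definition 5.3.** A point $b\in M_n$ is a *$K$-center of pitch $\beta$* if $(M_n-b)/\beta$ contains a disk with the following two properties.

- It contains the whole intersection of this surface with $B(0,K)$.
- It is a normal graph of $C^2$-norm at most $1/K$ over $H\cap B(0,K+1)$. Here $H$ is a helicoid whose axis contains $0$, with $\kappa=1$ on the axis.

**Proposition 5.4.** *For each $\varepsilon>0$ there is $C_\varepsilon$ such that the following holds for every $K$ and all large $n$. Outside a set of measure at most $2\varepsilon r_n$, each point of $M_n$ lies within intrinsic distance $C_\varepsilon\beta$ of a $K$-center of some pitch $\beta$.*

*Proof.* By compactness, we can choose $C_\varepsilon$ so that the conclusion holds along any sequence in $T_n$ whose picture is a helicoid. If the proposition fails, there are therefore sets $Y_n\subset T_n$, with $\mu(Y_n)\ge\varepsilon r_n$, all of whose pictures are catenoids or Riemann examples.

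**Cutting along necks.** By a *neck circle* we mean the waist of a catenoid, or the smallest circle between two consecutive ends of a Riemann example. Neck circles vary continuously with the surface, also when Riemann examples degenerate to a catenoid.

By compactness, there is a constant $\Lambda$ such that each $x\in Y_n$ has a convex plane section of $M_n$ in $B(x,\Lambda h(x))$ that approximates a neck circle. We call it a *neck*. It spans a planar disk whose interior misses $M_n$. The measures $\mu(B(x,5\Lambda h(x)))$ are uniformly bounded. So Vitali's lemma provides $N\ge c\,r_n$ necks lying in disjoint balls, with $c>0$ independent of $n$.

Cut $M_n$ along these necks. There are at least $N-g_n$ components, with $2N$ boundary curves in all. Hence at least $(N-3g_n)/2\ge N/3$ components have at most two boundary curves. At most $g_n$ components have positive genus.

Let $T_n'$ be given by Proposition 5.1 for the value $c/20$. Counting shows that some component $\Sigma_n$ has the following properties.

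- (B1) It has genus zero and at most two boundary curves.
- (B2) It contains neither the top nor the bottom end.
- (B3) $\mu(\Sigma_n)$ is bounded independently of $n$, and $\mu(\Sigma_n\setminus T_n')<1$.

**Subdividing $\Sigma_n$.** Consider the pictures at the boundary necks of $\Sigma_n$ and at points of $T_n'\cap\Sigma_n$. By Remark 5.2, a boundary neck that enters one of these pictures converges to a neck circle of it.

A helicoid and half of a Riemann example have infinite total curvature. So by (B3), no picture is a helicoid, and a Riemann example can occur only if $\Sigma_n$ lies between two boundary necks in that picture. Each catenoid contributes at least $2\pi-o(1)$ to $\mu(\Sigma_n)$. We may therefore assume that there are finitely many pictures, and that $T_n'\cap\Sigma_n$ stays in bounded parts of them.

Cut $\Sigma_n$ along plane sections approximating the finitely many remaining neck circles that it contains. By (B1), the pieces form a tree, and one piece $P_n$ has $l\le2$ boundary curves. We claim that $P_n$ has exactly one end. Let $k$ be its number of ends.

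*Case 1: the boundary curves of $P_n$ approximate waists of catenoids.* By (B3), $\mu(P_n)$ differs from $2\pi l$ by at most $1+o(1)$. Gauss–Bonnet gives $\mu(P_n)=2\pi(2k+l-2)+o(1)$. Hence $k=1$.

*Case 2: $P_n$ lies between consecutive neck circles of a Riemann example.* A large circle around the planar end between them cuts off a domain $O_n\subset P_n$ with one boundary curve and with $\mu(O_n)<2$. By Gauss–Bonnet, $\mu(O_n)$ is close to $4\pi(k-1)$, so $k=1$. Applying Remark 4.2 for arbitrarily large circles shows that the Riemann example has horizontal ends.

**The flux of the necks.** Attach to $P_n$ the planar disks spanned by its boundary curves. The result is a properly embedded topological plane, disjoint from $M_n\setminus P_n$. By (B2), $M_n$ has ends on both sides of this plane.

So $l=2$, and the two boundary curves lead to opposite sides. Each of them therefore separates $M_n$ and has vertical flux. In Case 1, it follows that the limit catenoids have vertical axes.

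In both cases, we can now move the boundary curves slightly to make them horizontal and strictly convex. This contradicts Lemma 4.1. ∎

### 5.4 Finding an end stretched between two helicoids

**Lemma 5.5.** *There are $\Lambda_n\to\infty$ and pairwise disjoint closed intrinsic balls in $M_n$, called blocks, with the following properties.*

*(C1) There are $o(r_n)$ blocks, and their complement has measure $o(r_n)$.*

*(C2) The center of a block of radius $R$ is a $K$-center of pitch $\beta$, with $\beta\le R$ and $K\beta\ge\Lambda_nR$.*

*Proof.* Fix $\varepsilon$, then $L\ge(C_\varepsilon+1)/\varepsilon$, then $K$ much larger than $L/\varepsilon$. Choose a maximal set of $K$-centers whose mutual distances are at least $2L$ times the larger of the two pitches. Nearby centers lie along the same approximate axis and have almost the same pitch, which we use as the unit of length.

For each chosen center, take the arc of the axis formed by the points within distance $3L$ of it that are closer to it than to any other chosen center. Shorten this arc by one unit at each end, and take the intrinsic ball having it as a diameter.

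These balls are disjoint, their radii lie between $L/2$ and $3L$, and each has measure at least $L$. So there are $O(r_n/L)$ of them. They cover the points described in Proposition 5.4, except for measure $O(C_\varepsilon+1)$ per ball near the ends of the arcs. The uncovered measure is thus $O(\varepsilon)r_n$. Now let $\varepsilon\to0$ slowly as $n\to\infty$. ∎

From now on we write $M$ and $\Lambda$ for $M_n$ and $\Lambda_n$. The *picture of a block* is the disk in Definition 5.3. It has nonpositive curvature, so the distance to the center of the block is convex along geodesics within distance $\Lambda R/2$.

Let $M^\circ$ be $M$ with the interiors of the blocks removed. Let $\gamma_j$ be the shortest loop in $M^\circ$ homotopic in $M^\circ$ to a loop around the $j$-th end. The space $M^\circ$ is locally CAT(0). As for the funnels of a hyperbolic surface, the following standard facts hold.

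- (D1) $\gamma_j$ is $C^1$, and consists of geodesic arcs and arcs of boundaries of blocks.
- (D2) The outward normal geodesics of $\gamma_j$ parametrize an annular end $E_j\subset M^\circ$, with metric $dt^2+J^2ds^2$ and $J\ge1$. In particular, the projection $E_j\to\gamma_j$ does not increase length.
- (D3) The $E_j$ have disjoint interiors. By Gauss–Bonnet, $\mu(E_j)$ plus the total turning of $\gamma_j$ equals $2\pi$.

By (C1), there are $\eta=\eta_n\to0$ such that any disjoint family of subsets of $M^\circ$ has only $o(r_n)$ members of measure greater than $\eta$. Call $E_j$ *good* if $\mu(E_j)\le\eta$.

By (D3), the loop of a good end meets a block. It is not the boundary of a block, since it is essential in $M$. The arcs into which the blocks divide these loops will be called *edges*.

**Claim 5.6.** *The endpoints of a subarc of length $\ell$ of an edge are at Euclidean distance at least $(1-o(1))\ell$.*

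*Proof.* Consider the parallel curves of the subarc in $E_j$, at distances $t\le\sqrt\eta\,\ell$. Since $J_{tt}=\kappa^2J$, each has total geodesic curvature at most $\eta$ and length between $\ell$ and $2\ell$. By the Cauchy–Schwarz inequality and averaging in $t$, one of them satisfies $\int\kappa\,ds\le2\eta^{1/4}$. That curve has total curvature $o(1)$ in $\mathbb R^3$, and its endpoints are within $\sqrt\eta\,\ell$ of the original ones. ∎

No edge joins a block to itself. By convexity, such an edge would have length at least $\Lambda R/4$, whereas its endpoints are at distance at most $2R$.

Also, no edge has an end $E_j$ on both of its sides. Indeed, an edge is tangent to a block at each endpoint, and by (D2) the end lies on the side opposite to that block.

The blocks and edges thus form a graph without loops, embedded in $\overline M$, and every good end is one of its faces. A *bigon* is a face that is a disk with two sides.

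**Claim 5.7.** *Some good end $E$ is a bigon whose adjacent faces are bigons of measure at most $\eta$.*

*Proof.* Let $V$ be the number of blocks and $\deg f$ the number of sides of a face $f$. Euler's formula gives
$$\sum_f\big(\deg f-2\chi(f)\big)=2V+4g_n-4.$$
Bigons contribute zero. For any other face, the summand is at least $\frac13\deg f$. So only $o(r_n)$ edges border a face that is not a bigon. Only $o(r_n)$ edges border a bigon of measure greater than $\eta$. Since there are $(1-o(1))r_n$ good ends, one of them has no edge of either kind. ∎

### 5.5 A separating cycle with non-vertical flux

Let $\sigma_1,\sigma_2$ be the edges of $E$. They join blocks $B,B'$, with centers $b,b'$ and radii $R,R'$. Put $d=|b-b'|$, and let $\rho$ be the intrinsic distance to $B\cup B'$.

By Claim 5.6, both edges have length $(1+o(1))d+O(R+R')$. Moreover,
$$d\ge\tfrac1{10}\Lambda\max\{R,R'\}.\tag{5.1}$$
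Otherwise the essential loop $\partial E$ would lie in the picture of the larger block, which is a disk.

**Claim 5.8.** *Uniformly for $y\in E$, we have $\kappa\le o(1)/\rho(y)$ on $B_M(y,\rho(y)/2)$.*

*Proof.* Let $Y$ be the union of $E$, its adjacent bigons, and the good ends across the far edges of these bigons. Then $\mu(Y)\le5\eta$.

A path from $y$ that avoids $B\cup B'$ can leave $Y$ only by entering one of those far ends through its edge, and leaving that end elsewhere. Project this last portion to the boundary of the end. By (D2), we obtain a path from $y$ to $B\cup B'$ of no greater length. Hence $B_M(y,\rho(y))\subset Y$, and (R2) applies. ∎

Let $\sigma$ be the subarc of $\sigma_1$ obtained by deleting a length $\sqrt\Lambda R$ at $B$ and a length $\sqrt\Lambda R'$ at $B'$. For $p\in\sigma$, let $p'\in\sigma_2$ be the point at the same fraction of total length. By Claim 5.6, $\rho(p)$ is $1+o(1)$ times the arclength from $p$ to the nearer endpoint of $\sigma_1$, and the same holds for $p'$.

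**Claim 5.9.** *Uniformly on $\sigma$, we have $|p-p'|=o(\rho(p))$ and $|\nu(p)-\nu(p')|=o(1)$. Moreover, $\nu$ tends to a vertical vector at the midpoint of $\sigma_1$.*

*Proof.* Parametrize both edges by arclength from $B$, and let $\sqrt\Lambda R\le s\le(\frac12+o(1))d$. Let $\alpha\in[0,2\pi]$ be the turning of $\partial E$ along $\partial B$. This arc of $\partial B$ has length at most $2\pi R$.

Define a path $c_s\subset E$ as follows. It leaves $\sigma_1(s)$ along the outward normal for a distance $s$, follows the parallel curve of $\partial E$ around $B$, and descends along the normal to $\sigma_2(s)$. Its length is $O(s)$, and $\rho\ge s/3$ on it. By Claim 5.8, $\nu$ varies by $o(1)$ along $c_s$.

Since $\mu(E)\to0$, the curve $(c_s-b)/s$ converges to the corresponding curve in a flat sector of angle $\pi+\alpha$, immersed in a plane with its vertex at the origin. Therefore
$$|\sigma_1(s)-\sigma_2(s)|=2s\,|\cos(\alpha/2)|+o(s).$$
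For $s=d/2$, Claim 5.6 places both points within $o(d)$ of the midpoint of $[b,b']$. Hence $\alpha\to\pi$. The same argument applies from $B'$, and the first assertion follows.

The parallel loop of $\partial E$ at distance $d$ has length $O(d)$. By Claim 5.8, $\nu$ varies by $o(1)$ along it, and along the normal segment joining it to the midpoint of $\sigma_1$. Remark 4.2 gives the last assertion. ∎

By Claims 5.8 and 5.9, $M$ contains graphs $S_1(p)\ni p$ and $S_2(p)\ni p'$ over the disk of radius $\rho(p)/4$ centered at $p$ in $T_pM$. Both have height $o(\rho(p))$ and gradient $o(1)$.

**Claim 5.10.** *For $p\in\sigma$, the graphs $S_1(p)$ and $S_2(p)$ are disjoint. Over the disk of radius $\rho(p)/5$, the part of $M$ strictly between them is a single graph, with gradient $o(1)$.*

*Proof.* First let $p$ be the endpoint of $\sigma$ near $B$, so that $s=\sqrt\Lambda R$. The path $c_s$ lies in the picture of $B$. By Claim 5.8, its distance from the axis is comparable to $s$, which is much larger than the pitch. So it lies in one of the two spiralling halves of the helicoid.

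Since $\alpha\to\pi$, it winds once around the axis. Hence $S_1(p)$ and $S_2(p)$ are consecutive turns of that half. Exactly one sheet, belonging to the other half, lies between them.

Now advance along $\sigma$ in steps of length at most $\rho/20$. Disjointness persists, because overlapping sheets of an embedded minimal surface are disjoint or coincide. Suppose that the second assertion, with gradient bound $1/10$, first fails at a point $p_n$. By the preceding step, there is a single intermediate graph over the disk of radius $\rho(p_n)/10$.

Rescale by $1/\rho(p_n)$. The part of $M$ between the two graphs is a properly embedded minimal surface in a solid cylinder of radius $1/4$. It converges as a set into the central disk, with multiplicity one near the center. By (R1), the convergence is smooth with multiplicity one, a contradiction. The same argument shows that the gradient is uniformly $o(1)$. ∎

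**Construction of the cycle.** Let $\mathcal W$ be the strip formed by the segments normal to $M$ that run from $p\in\sigma$ to $S_2(p)$. By Claim 5.10, it meets $M$ in exactly three curves: $\sigma$, a curve $\sigma^*$ on the intermediate sheets, and a curve $\widehat\sigma$ on the sheets $S_2$.

The curve $\widehat\sigma$ is homotopic to a subarc of $\sigma_2$ through short arcs in the sheets $S_2$. Add this homotopy to $E$. We obtain a locally finite 2-chain $\widehat E$ in $M$. Its boundary is $\sigma-\widehat\sigma$, together with arcs in the balls $B(b,3\sqrt\Lambda R)$ and $B(b',3\sqrt\Lambda R')$.

Push $\widehat E$ slightly off $M$ in the direction of $\nu$, and let the sides of $\mathcal W$ follow. By Claim 5.9, both sides move in the same direction. So the adjusted strip crosses $M$ along $\sigma^*$ and along exactly one of $\sigma,\widehat\sigma$. Call these two curves the *long curves*.

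The boundary of the union of the pushed chain and the strip consists of a cycle in each of the two balls. Fill each cycle, inside its ball, by a 2-chain transverse to $M$. The result is a locally finite 2-cycle $Z$ in $\mathbb R^3$, and $\Gamma=Z\cap M$ is a compact 1-cycle.

Since $Z$ bounds in $\mathbb R^3$, $\Gamma$ bounds a locally finite chain in $M$. Thus $\Gamma$ is homologous to an integer combination of loops around the ends, and
$$\operatorname{Flux}(\Gamma)\ \text{is vertical}.\tag{5.2}$$

**Computation of the flux.** The cycle $\Gamma$ consists of the two long curves and of a 1-chain in the picture of each block. These pictures are simply connected, so the flux of each such chain depends only on its boundary. That boundary consists of two endpoints of the long curves, at intrinsic distance $O(\sqrt\Lambda\max\{R,R'\})$ from each other. By (5.1), these chains contribute $o(d)$.

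Each long curve has length $(1+o(1))d$. Both are oriented as intersections of $M$ with the same oriented strip. So along both, the conormal is $o(1)$-close to the chosen unit normal of $\mathcal W$.

Fix $\theta>0$. At distance at least $\theta d$ from the blocks, Claims 5.6, 5.8 and 5.9 show that $\sigma$ is asymptotically straight and that $\nu$ is asymptotically vertical. There the normal of $\mathcal W$ converges to a constant horizontal unit vector $e$. The remaining parts of the long curves have total length $O(\theta d)$. Letting $n\to\infty$ and then $\theta\to0$, we obtain
$$\frac{\operatorname{Flux}(\Gamma)}{d}\longrightarrow2e.$$
This contradicts (5.2), and Theorem 1.1 is proved. ∎

## 6. Index and genus of embedded minimal surfaces

Meeks, Pérez and Ros [14] deduced from their theorem that the index, when finite, is bounded by some function of the genus. Theorem 1.1 determines its order of growth.

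**Corollary 6.1.** *There is a constant $C$ such that every complete, connected, embedded, non-flat minimal surface $M\subset\mathbb R^3$ of finite index and genus $g$ satisfies*
$$4\pi(g+1)\le\mu(M)\le C(g+1),\qquad\frac{2g+3}{3}\le\operatorname{Index}(M)\le C(g+1).$$

*Proof.* The surface has finite total curvature [9], and $r\ge2$ since it is not flat. The first pair of inequalities follows from (1.1) and Theorem 1.1.

Chodosh and Maximo [4] proved that $3\operatorname{Index}(M)\ge2g+4r-5$ when the ends are embedded. Tysk [22] proved that the index is at most $8$ times the degree of the Gauss map, which is $g+r-1$. These give the second pair. ∎

## 7. Appendix: Results from the literature used in this paper

**(R1) Convergence without area bounds** (White [23]). Let $\Omega\subset\mathbb R^3$ be open. Suppose that properly embedded minimal surfaces without boundary in $\Omega$ converge as sets to a subset of a smooth, connected, properly embedded surface $S\subset\Omega$. If they converge weakly to $S$ with multiplicity one near some point of $S$, then they converge to $S$ smoothly with multiplicity one throughout $\Omega$.

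**(R2) Small total curvature** (Choi and Schoen [5]). There are $\varepsilon_0,C>0$ with the following property. If a complete minimal surface in $\mathbb R^3$ satisfies $\mu(B_M(y,s))\le\varepsilon\le\varepsilon_0$, then $\kappa^2\le C\varepsilon/s^2$ on $B_M(y,s/2)$.

**(R3) Countable singular sets** (Meeks, Pérez and Ros [16]). Let $W\subset\mathbb R^3$ be closed and countable. Suppose that complete embedded minimal surfaces have locally bounded curvature in $\mathbb R^3\setminus W$ and converge there to a lamination. If this lamination has a non-flat leaf $L$ of finite genus, then $L$ is its only leaf, and $\overline L$ is a smooth, properly embedded minimal surface.

This combines two statements of [16]. By item 6 of Theorem 1.5 there, $L$ is the only leaf and is proper outside a closed countable singular set. By Section 2 there, an isolated singularity of a properly embedded minimal surface of finite genus is removable. A non-empty closed countable set has an isolated point, so the singular set is empty.

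**(R4) Planar domains** (Meeks, Pérez and Ros [15], completing [7, 8, 12, 17]). A connected, properly embedded, non-flat minimal surface of genus zero in $\mathbb R^3$ is a catenoid, a helicoid or a Riemann minimal example.
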